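\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand*{\p}{\mathbb{P}}
\newcommand*{\e}{\mathbb{E}}
\newcommand*{\D}{\mathrm{d}}
\newcommand*{\mbR}{\mathbb{R}}
\newcommand*{\mcF}{\mathcal{F}}
\newcommand*{\mcK}{\mathcal{K}}
\newcommand*{\mcS}{\mathcal{S}}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\osc}{\operatorname{osc}}
\newcommand*{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[L\'evy processes reflected in an orthant]{Existence, uniqueness and domination for\\ L\'evy processes reflected in an orthant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study L\'evy processes obliquely reflected in an orthant of arbitrary dimension, allowing reflection matrices for which the Skorokhod problem has many solutions. The free process is only assumed to move in all directions on a common scale at small times. This covers every L\'evy process with a non-degenerate Gaussian part and every non-degenerate stable process of index $\alpha>1$. We prove that the reflected process exists if and only if the reflection matrix is completely-$\mcS$, and that it is unique in law once a priority rule for resolving single jumps is fixed. This extends the theorem of Taylor and Williams from Brownian motion to processes with jumps, and it yields the Feller property and an invariance principle. For symmetric matrices and a generic mean we also find which components dominate: the possible velocities of the reflected process correspond exactly to the local minimizers of a quadratic program. Finally, two examples show how uniqueness fails outside our assumptions.
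\end{abstract}

\maketitle

\section{Introduction}
Workloads in a queueing network and capitals of companies that support each other are commonly modelled by a process reflected in the orthant. The model is specified by a free process $X$ and a reflection matrix $R$ through the Skorokhod problem. For the matrices of~\cite{HR,DI} this problem has a unique solution for each input path, and any L\'evy process can serve as the input. The natural class, however, is the much larger class of completely-$\mcS$ matrices, for which an input path may have many solutions~\cite{BEK}. For a non-degenerate Brownian motion the situation is settled by~\cite{RW,TW}: the reflected process exists if and only if $R$ is completely-$\mcS$, and it is then unique in law. Pathwise uniqueness may fail~\cite{BB}.

No counterpart of this theorem seems to be known for L\'evy input. The gap is apparent in the work of Fomichov, Franceschi and Ivanovs~\cite{FFI}, who show that, in a quadrant with reflection pointing away from the origin, one component eventually dominates the other. They construct the model for a Brownian motion, possibly with compound Poisson jumps, and for processes having a component that does not become negative immediately. For other inputs, such as a symmetric stable process, the existence of a strong Markov reflected process and its continuity in the input remain hypotheses of their theorems. The recent paper~\cite{BC} concerns inputs with finitely many jumps and matrices with non-positive off-diagonal entries.

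In this paper we establish the Taylor--Williams theorem for L\'evy processes in any dimension, see Theorem~\ref{thm:main}. Our assumption involves only the small-time behaviour of $X$. The jumps may have both signs, their measure may be singular, and neither moments nor self-similarity are required. The corresponding invariance principle is Theorem~\ref{thm:inv}. We then return to the question of~\cite{FFI} and answer it in any dimension for symmetric $R$ and a generic mean, see Theorem~\ref{thm:dom}. The class of symmetric matrices contains, up to rescaling, the two-dimensional matrices of~\cite{FFI}.

Let us comment on the method. As in~\cite{TW}, we use induction on the dimension and reduce uniqueness to a ratio limit theorem at the origin, an idea going back to~\cite{BP,KW}. In those papers the ratio limit comes from scaling and the Krein--Rutman theorem. Costantini and Kurtz~\cite{CK} replaced this by a minorization of the conditioned process, assuming that survival probabilities are comparable on each sphere. Jumps create two obstacles: the process can skip any number of scales, and no Harnack inequality is available. We overcome the first by Wiener--Hopf factorization, which shows that leaving the origin gradually is much more likely than leaving it by one jump. For the second, we obtain the required comparison only along a sequence of well-chosen radii, by a growth argument in the spirit of~\cite{KS}, and show that this suffices.

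The paper is organized as follows. Section~\ref{sec:def} defines the model and Section~\ref{sec:res} states the main result. Estimates valid for all solutions are collected in Section~\ref{sec:est}. Existence is proven in Section~\ref{sec:ex} and uniqueness in Section~\ref{sec:uni}. Section~\ref{sec:dom} is devoted to domination, and Section~\ref{sec:non} contains examples of non-uniqueness.

\section{Definition of the model}
\label{sec:def}
Let $X$ be a c\`adl\`ag L\'evy process in $\mbR^d$ with L\'evy measure $\nu$, and let $R$ be a $d\times d$ matrix. Inequalities between vectors are componentwise, $\one=(1,\dots,1)$, and $x_I$, $R_I$ denote the subvector and the principal submatrix indexed by $I\subset\{1,\dots,d\}$. We write $B(x,r)$ for a closed Euclidean ball and $|A|$ for the Lebesgue measure of a set $A$.

\subsection{Skorokhod problem}
A \emph{solution} started at $y\in\mbR_+^d$ consists of a probability space with a right-continuous filtration $\mcF_t$, an $\mcF_t$-L\'evy process $X$ with the given law, and an adapted c\`adl\`ag process $L$ such that a.s.
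\begin{equation}
\label{eq:sp}
Y(t)=y+X(t)+RL(t)\in\mbR_+^d,\qquad t\ge0,
\end{equation}
and for every $i$
\begin{itemize}
\item[(i)] $L_i$ is non-decreasing and $L_i(0)=0$,
\item[(ii)] $\int_0^\infty 1\{Y_i(t)>0\}\,\D L_i(t)=0$.
\end{itemize}
The matrix $R$ is \emph{completely-$\mcS$} if for each non-empty $I$ there is $u>0$ with $R_Iu>0$. We assume this throughout, except when proving that it is necessary.

\subsection{Linear complementarity problem}
\label{sec:lcp}
At any time $t$ the jump $l=\Delta L(t)$ solves
\begin{equation}
\label{eq:lcp}
l\ge0,\qquad x+Rl\ge0,\qquad l\cdot(x+Rl)=0,
\end{equation}
where $x=Y(t-)+\Delta X(t)$. This problem is solvable for all $x$ when $R$ is completely-$\mcS$~\cite{Cottle}. It may have several solutions, and so the model must say which one is used.

If $R_I$ is invertible or $I$ is empty, let $l^I(x)$ be equal to $-R_I^{-1}x_I$ on $I$ and to $0$ elsewhere. Let $N$ be the union of the hyperplanes $\{l^I_i(x)=0\}$, $i\in I$, and $\{(x+Rl^I(x))_j=0\}$, $j\notin I$, over all such $I$, together with the subspaces $\{x\colon x_I\in\operatorname{range}R_I\}$ for singular $R_I$. This is a closed null set. For $x\notin N$ a solution of~\eqref{eq:lcp} with support $I$ must equal $l^I(x)$, and the family of supports of the solutions is locally constant in $x$.

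Fix a total order on the subsets of $\{1,\dots,d\}$, and for $x\notin N$ let $\ell(x)$ be the solution whose support comes first. The map $\ell$ is continuous off $N$. We call a solution of~\eqref{eq:sp} \emph{admissible} if a.s.
\[
\Delta L(t)=\ell\big(Y(t-)+\Delta X(t)\big)\qquad\text{whenever }Y(t-)+\Delta X(t)\notin N.
\]
The rule of~\cite{FFI} corresponds to putting $\{1,2\}$ first. Every solution is admissible if $X$ has no negative jumps, or if all principal minors of $R$ are positive, since then the relevant problems~\eqref{eq:lcp} have only one solution.

\subsection{Basic properties}
We use two known facts. Firstly, the transpose of $R$ is also completely-$\mcS$~\cite[Lemma~3]{RW}, so there are unit vectors $v^I>0$ with $R_I^\top v^I>0$. Writing $v$ for the vector corresponding to the full index set, we get
\begin{equation}
\label{eq:v}
v\cdot\big(Y(t)-Y(s)\big)\ge v\cdot\big(X(t)-X(s)\big),\qquad s\le t.
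\end{equation}
Secondly, by the oscillation inequality~\cite[Theorem~5.1]{W98} there is a constant $C_R$ such that any c\`adl\`ag paths satisfying~\eqref{eq:sp}, (i) and (ii) obey
\begin{equation}
\label{eq:osc}
\osc(Y,[s,t])+\osc(L,[s,t])\le C_R\osc(X,[s,t]),
\end{equation}
where $\osc$ is the diameter of the range. In particular, $|\Delta Y|+|\Delta L|\le C_R|\Delta X|$. Applied to a path with one jump, \eqref{eq:osc} shows that each solution of~\eqref{eq:lcp} at $x=y+w$, $y\ge0$, has $|l|\le C_R|w|$. We choose $C_R$ so that it serves all principal submatrices as well.

We also use the standard fact that, conditionally on $\mcF_S$ for a finite stopping time $S$, the increments of $(X,L)$ after $S$ form a solution started at $Y(S)$, which is admissible if the original one is. Hence an estimate valid for all solutions can be applied after any stopping time.

\section{Well-posedness}
\label{sec:res}
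\subsection{Assumptions}
We assume that there are $\ve_0>0$ and a continuous strictly increasing function $T$ on $[0,1]$, with $T(0)=0$, such that
\begin{gather}
\label{A1}\tag{A1}
\text{the family }X(T(r))/r,\ r\in(0,1],\text{ is tight},\\
\label{A2}\tag{A2}
\p\{e\cdot X(T(r))>\ve_0r\}\ge\ve_0\quad\text{for all }r\in(0,1]\text{ and all unit vectors }e.
\end{gather}
Thus $T(r)$ is the time needed to travel a distance $r$, and every direction is possible. This is a two-sided form of stochastic compactness at zero, cf.~\cite{MM}. We put $T(r)=T(1)$ for $r>1$. The assumptions are inherited by every subvector $X_I$.

Suppose that $X(t)/b(t)$ converges in law as $t\downarrow0$, where $b$ is continuous and strictly increasing with $b(0)=0$, and that the limit is not concentrated on any half-space $\{e\cdot z\le0\}$. Then, by compactness of the sphere, \eqref{A1} and~\eqref{A2} hold with $T(r)=b^{-1}(r_1r)$ for a small $r_1>0$. This covers:
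\begin{itemize}
\item any L\'evy process with a non-degenerate Gaussian part;
\item any non-degenerate stable process of index $\alpha\in(1,2)$, and any non-degenerate strictly $1$-stable process, with an arbitrary drift;
\item any non-degenerate symmetric stable process of index $\alpha<1$.
\end{itemize}
An independent compound Poisson process may be added in each case. Drifted compound Poisson processes themselves are not covered; in the quadrant they are treated in~\cite{FFI}.

\subsection{The result}

\begin{thm}[Existence and uniqueness]
\label{thm:main}
Assume~\eqref{A1} and~\eqref{A2}. Solutions exist for all $y\in\mbR_+^d$ if and only if $R$ is completely-$\mcS$. In this case for every $y$ there is an admissible solution, and the law of $(X,Y,L)$ is the same for all admissible solutions started at $y$. These laws make $Y$ a Feller, and hence strong Markov, process.
\end{thm}

\begin{thm}[Invariance principle]
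\label{thm:inv}
Assume~\eqref{A1} and~\eqref{A2}, and let $R$ be completely-$\mcS$. Let $X^{(n)}$ be c\`adl\`ag processes started at $0$, with independent increments with respect to their filtrations, converging in law to $X$ in the $J_1$-topology. Let $(Y^{(n)},L^{(n)})$ be any adapted admissible solutions driven by $X^{(n)}$ and started at $y^{(n)}\to y$. Then $(X^{(n)},Y^{(n)},L^{(n)})$ converges in law to the admissible solution $(X,Y,L)$ started at $y$.
\end{thm}

The approximating processes may be random walks or arbitrary L\'evy processes. For our class of inputs these theorems verify the two standing hypotheses of~\cite{FFI} mentioned in the introduction.

The proof has three parts. Away from the origin some component is positive, so that the problem is locally of lower dimension, and induction determines the law until the origin is hit. Next we show that the process conditioned to reach a fixed distance forgets where near the origin it started. This determines the exit law from a ball for solutions started at the origin. Finally, the parts of the path spent leaving the origin are shown to be negligible.

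\section{Basic estimates}
\label{sec:est}
Assumptions~\eqref{A1} and~\eqref{A2} are in force until the end of Section~\ref{sec:dom}. Positive constants $c,C$ may change from line to line and, unless stated otherwise, depend only on $R$ and the law of $X$. Solutions in this section need not be admissible.

\subsection{The free process}
Let $X^r(t)=X(tT(r))/r$. For L\'evy processes convergence in law at time $1$ implies convergence of the processes~\cite[Theorem~15.17]{Kal}. So the family $X^r$, $r\in(0,1]$, is relatively compact, and each limit point $\hat X$ is a L\'evy process with $\p\{e\cdot\hat X(1)\ge\ve_0\}\ge\ve_0$ for all unit $e$. In particular,
\begin{equation}
\label{eq:small}
\sup_{r\le1}\p\Big\{\sup_{s\le t}|X^r(s)|>K\Big\}\to0
\end{equation}
both as $t\to0$ with $K$ fixed and as $K\to\infty$ with $t$ fixed.

\begin{lem}[Scaling]
\label{lem:scal}
There is $a>0$ such that
\[
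T(2u)\le CT(u),\qquad \nu\{|w|>u\}\le C/T(u),\qquad T(\lambda r)\le C\lambda^aT(r)
\]
for $u>0$ and $\lambda,r\in(0,1]$. Moreover, $|\e e^{i\xi\cdot X^r(t)}|\le e^{-ct|\xi|^a}$ for $|\xi|\ge1$, so that $X(t)$ has a density for all $t>0$.
\end{lem}

\begin{proof}
If $T(r_n)/T(2r_n)\to0$ with $r_n\le1/2$, then $X^{r_n}(1)=2X^{2r_n}(T(r_n)/T(2r_n))\to0$ in probability by~\eqref{eq:small}, contradicting~\eqref{A2}. This gives the first bound. For large $K$ we have
\[
\exp\big(-T(r)\nu\{|w|>2Kr\}\big)\ge\p\Big\{\sup_{s\le1}|X^r(s)|\le K\Big\}\ge1/2,
\]
which gives the second. If $t_n=T(r_n/n)/T(r_n)>1/2$ for all $n$, then $X^{r_n}(t_n)=X^{r_n/n}(1)/n\to0$, and some limit point $\hat X$ vanishes at a time in $[1/2,1]$, which is impossible. Hence $T(r/n)\le T(r)/2$ for some $n$ and all $r\le1$, and the third bound follows.

Write $|\e e^{i\xi\cdot X(t)}|=e^{-t\Psi(\xi)}$, and let $H$ be the difference of two independent copies of $X^r(1)$. By~\eqref{A1} and~\eqref{A2} there is $K\ge1$ with $\p\{2\ve_0\le e\cdot H\le K\}\ge\ve_0^2/2$ for all $r$ and $e$. Therefore $\e(1-\cos(e\cdot H/K))\ge c$, and so $T(r)\Psi(e/(Kr))\ge c$. Using this with $r/(K|\xi|)$ in place of $r$ we get $T(r)\Psi(\xi/r)\ge cT(r)/T(r/(K|\xi|))\ge c|\xi|^a$.
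\end{proof}

\begin{lem}[One step]
\label{lem:step}
There are $r_0\in(0,\ve_0/2]$ and $c_0,C_0>0$ such that for each $r\le r_0$ there is a time $\theta(r)\le C_0T(r)$ with
\[
\p\Big\{X(\theta(r))\in A,\ \sup_{t\le\theta(r)}|X(t)|\le C_0r\Big\}\ge c_0r^{-d}|A|\qquad\text{for all Borel }A\subset B(0,r).
\]
\end{lem}

\begin{proof}
Otherwise there are $r_n\to0$ for which the claim fails with $C_0=1/c_0=n$, and we may assume that $X^{r_n}\to\hat X$. By Lemma~\ref{lem:scal} and Fourier inversion, for each $t>0$ the densities $p^n_t$ of $X^{r_n}(t)$ converge uniformly to a bounded continuous density $p_t$ of $\hat X(t)$.

The open sets $G_t=\{p_t>0\}$ satisfy $G_s+G_t\subset G_{s+t}$. The set $G_1\cap\mathbb{Q}^d$ lies in no half-space $\{e\cdot z\le0\}$. So $0$ is a convex combination of finitely many of its points, and the coefficients can be taken rational. Hence $0\in G_m$ for some integer $m$, and $B(0,1)\subset G_k$ for a large multiple $k$ of $m$. Thus $p_k^n\ge c_1>0$ on $B(0,1)$ for large $n$.

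If a path ends in $B(0,1)$ at time $k$ after leaving $B(0,K)$, then on one of the two halves of $[0,k]$ it moves farther than $(K-1)/2$ from its initial value. The increment over the other half is independent of this event. So for $A\subset B(0,1)$
\[
\p\Big\{X^{r_n}(k)\in A,\ \sup_{t\le k}|X^{r_n}(t)|>K\Big\}\le2\,\p\Big\{\sup_{t\le k/2}|X^{r_n}(t)|>\tfrac{K-1}2\Big\}\|p^n_{k/2}\|_\infty|A|.
\]
By~\eqref{eq:small} this is at most $c_1|A|/2$ for large $K$, uniformly in $n$. Taking $\theta(r_n)=kT(r_n)$ we reach a contradiction.
\end{proof}

A \emph{step of size $r$} will mean a time interval of length $\theta(r)$ during which $X$ stays within $C_0r$ of its initial value. During such a step $Y$ moves by at most $C_1r$, where $C_1=2C_RC_0$.

\subsection{The reflected process}

\begin{lem}[Steering]
\label{lem:steer}
For every $K\ge1$ there are $c_K,C_K>0$ with the following property. For each $r\le r_0$ there is a time $\theta\le C_KT(r)$ such that for any solution, started at any $y$, and any Borel set
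\[
A\subset\{z\colon|z-y|\le Kr,\ \min\nolimits_iz_i\ge r/K\},
\]
we have
\[
\p\Big\{Y(\theta)\in A,\ \sup_{t\le\theta}|X(t)|\le C_Kr\Big\}\ge c_Kr^{-d}|A|.
\]
If $|y|\ge r/K$, we may add to this event the requirement that $Y\ne0$ on $[0,\theta]$.
\end{lem}

\begin{proof}
We first lift the components off the boundary, one at a time. Take $d$ consecutive steps of sizes $s_k=\eta^kr$, $k=1,\dots,d$, such that in the $k$th step all components of $X$ increase by at least $s_k/(4\sqrt d)$. This has probability at least $c_0^dc$. Choose $\eta\le1/2$ so that $2C_1\eta\le\min(1/(8\sqrt d),1/(2K))$.

We claim that for each $k$ a new component of $Y$ ends the $k$th step above $s_k/(4\sqrt d)$, with equality allowed. The later steps move it by at most $2C_1s_{k+1}\le s_k/(8\sqrt d)$, so it stays positive. Let $I$ be the set of components not yet lifted before the $k$th step. Only $L_I$ can increase during this step, and so $v^I\cdot Y_I$ increases at least as much as $v^I\cdot X_I$. Hence some component in $I$ increases by at least $s_k/(4\sqrt d)$, proving the claim. During these $d$ steps $Y$ stays within $r/(2K)$ of $y$. It ends at a point $y'\ge mr\one$, where $m=\min(\eta^d/(8\sqrt d),1/K)$.

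Now fix $z$ in the target set. The segment from $y'$ to $z$ has length at most $(K+1)r$ and lies in $\{x\ge mr\one\}$. Put $s=mr/(C_1+1)$ and divide the segment into $n=\lceil2(K+1)r/s\rceil$ equal parts. Take $n$ steps of size $s$, each ending within $s/4$ of the next division point. During these steps $Y>0$, so $Y$ has the increments of $X$, and the required increments lie in $B(0,s)$. By Lemma~\ref{lem:step} the resulting position has density at least $c_Kr^{-d}$ on $B(z,s/4)$. The total time does not depend on $y$ and $z$, and the lemma follows.
\end{proof}

Note that for $K=K_0:=2\sqrt d+2$ the target set contains the ball $B(y+r\one,r/2)$. Part (b) of the next lemma is a version of the boundary property of~\cite{RW}.

\begin{lem}[Negligible sets]
\label{lem:null}
The following holds a.s.\ for any solution.
\begin{itemize}
\item[(a)] The time spent by $Y$ in a given null set is zero. At every jump time of $X$ we have $Y(t-)\ne0$ and $Y(t-)+\Delta X(t)\notin N$.
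\item[(b)] If $d\ge2$, then $\int_0^\infty1\{Y(t-)=0\}\,\D L(t)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\chi$ be a measurable $\{0,1\}$-valued process such that, for some sequence $\delta\to0$,
\begin{equation}
\label{eq:dens}
\e\Big[\chi(u)\,\frac1\delta\int_u^{u+\delta}(1-\chi(s))\,\D s\Big]\ge c\,\e\chi(u)\qquad\text{for all }u.
\end{equation}
By Lebesgue's differentiation theorem the left side tends to zero for a.e.\ $u$. Hence $\chi=0$ a.e.

(a) Let $\chi(u)=1\{Y(u)\in A\}$, where $|A|=0$. Given $\mcF_u$, with probability at least $c$ we have $Y(u+\theta)\ge r\one/2$, where $\theta$ comes from Lemma~\ref{lem:steer} with $K=K_0$. By~\eqref{eq:small} and~\eqref{eq:osc}, with conditional probability at least $1/2$ the process then stays in the interior for a further time $\eta T(r)$, where $\eta$ is a small constant. There it has the increments of $X$, which have densities, so it spends no time in $A$. This proves~\eqref{eq:dens} with $\delta=(C_{K_0}+\eta)T(r)$. The statement about jumps follows from the compensation formula, because $\{0\}$ and all translates of $N$ are null sets.

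(b) Let $\Lambda=\sum_iL_i$ and $\Gamma(u)=\inf\{t\colon\Lambda(t)>u\}$, and put $\chi(u)=1\{\Gamma(u)<\infty,\ Y(\Gamma(u)-)=0\}$, with $Y(0-)=y$. We must show that $\chi=0$ a.e. On $\{\chi(u)=1\}$ there is no jump at the stopping time $\Gamma(u)$ by (a), so $Y(\Gamma(u))=0$ and $\Lambda(\Gamma(u))=u$.

Put $s=r/(4C_1+4)$. By Lemma~\ref{lem:steer}, with probability at least $c$ the process is steered from the origin into the ball of radius $s/16$ centred at $(s/8,r,\dots,r)$, and then makes a step of size $s$ in which $X_1$ decreases by at least $s/2$. During this step $Y_2>0$, while the first component of $RL$ must increase by at least $s/4$. So $\Lambda$ gains at least $cr$ at times when $Y(t-)\ne0$. Its total gain since $\Gamma(u)$ is at most $Cr$ by~\eqref{eq:osc}. This proves~\eqref{eq:dens} with $\delta=Cr$.
\end{proof}

Define
\[
\tau=\inf\{t\ge0\colon Y(t)=0\},\qquad\sigma_r=\inf\{t\ge0\colon|Y(t)|\ge r\},\qquad\gamma=1-\ve_0.
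\]
It is essential in the following that $\gamma<1$.

\begin{lem}[Escape from the origin]
\label{lem:esc}
Let $r\le r_0$. Any solution satisfies $\e\sigma_r\le CT(r)$. If it is started at $y$ with $0<|y|\le r$, then
\begin{gather}
\label{eq:esc}
\p\{\sigma_r<\tau\}\ge c\big(T(|y|)/T(r)\big)^\gamma,\\
\label{eq:over}
\p\{|Y(\sigma_r)|>u\mid\sigma_r<\tau\}\le CT(r)/T(u),\qquad u\ge r.
\end{gather}
\end{lem}

\begin{proof}
Let $\xi=v\cdot X$. On an interval of length $T(r/\ve_0)$ the process $\xi$ increases by more than $r$ with probability at least $\ve_0$, and then $|Y|>r$ by~\eqref{eq:v}. This gives the first claim.

Let $e_q$ be an independent exponential time of rate $q$, and let $I_q=-\inf_{t\le e_q}\xi(t)$. We recall the Wiener--Hopf factorization~\cite[Theorem~VI.5]{Ber}. The variable $I_q$ is infinitely divisible with zero drift and L\'evy measure $\int_0^\infty t^{-1}e^{-qt}\p\{-\xi(t)\in\D x\}\,\D t$ on $(0,\infty)$. It is independent of $\xi(e_q)+I_q$, which has the law of $\sup_{t\le e_q}\xi(t)$.

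Take $q=1/T(r)$ and $q'=K/T(|y|)$. Since $v\cdot y\ge c|y|$, by~\eqref{eq:small} we can fix $K\ge1$ so that $\p\{I_{q'}<v\cdot y\}\ge1/2$. In law, $I_q$ is the sum of $I_{q'}$ and an independent compound Poisson variable of total intensity
\[
\int_0^\infty\frac{e^{-qt}-e^{-q't}}t\,\p\{\xi(t)<0\}\,\D t\le\gamma\log\frac{q'}q+1.
\]
Here we used that $\p\{\xi(t)<0\}\le\gamma$ for $t\le T(1)$ and that $qT(1)\ge1$. Hence $\p\{I_q<v\cdot y\}\ge c(q/q')^\gamma$. Independently of this event, $\xi(e_q)+I_q>2r$ with probability at least $\ve_0\exp(-T(2r/\ve_0)/T(r))\ge c$. If both events occur, then by~\eqref{eq:v} $v\cdot Y$ is positive on $[0,e_q]$ and exceeds $2r$ at $e_q$. This proves~\eqref{eq:esc}.

Now let $r_k=2^{-k}r$. Applying~\eqref{eq:esc} after $\sigma_{r_k}$ we get $\p\{\sigma_{r_k}<\tau\}\le C(T(r)/T(r_k))^\gamma\,\p\{\sigma_r<\tau\}$. Splitting time at the $\sigma_{r_k}$, which vanish for large $k$, we obtain
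\[
\e[\sigma_r\wedge\tau]\le C\sum_{k\ge0}T(r_k)\,\p\{\sigma_{r_{k+1}}<\tau\}\le CT(r)\,\p\{\sigma_r<\tau\}\sum_{k\ge0}\Big(\frac{T(r_k)}{T(r)}\Big)^{1-\gamma}.
\]
The last sum is bounded by Lemma~\ref{lem:scal}. For $u\ge2r$ the event $\{|Y(\sigma_r)|>u,\ \sigma_r<\tau\}$ requires a jump of $X$ larger than $u/(2C_R)$ by the time $\sigma_r\wedge\tau$. By the compensation formula its probability is at most $C\,\e[\sigma_r\wedge\tau]/T(u)$. For $u\le2r$ the bound~\eqref{eq:over} is trivial.
\end{proof}

\section{Existence and approximation}
\label{sec:ex}
For the induction we let $X$ be a part of a larger $\mcF_t$-L\'evy process $Z=(X,X')$, with no assumptions on $X'$. We prove Theorem~\ref{thm:main} in the stronger form where the law of $(Z,L)$ is unique. The next lemma and its proof remain valid, without change, with these additional components.

\begin{lem}[Limits of solutions]
\label{lem:lim}
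In the setting of Theorem~\ref{thm:inv} the sequence $(X^{(n)},Y^{(n)},L^{(n)})$ is tight, and all its limit points are admissible solutions started at $y$. Admissible solutions exist for all $y$.
\end{lem}

\begin{proof}
By~\eqref{eq:osc} the supremum and the $J_1$-modulus of the triple are controlled by those of $X^{(n)}$, which gives tightness. Let $(X,Y,L)$ be a limit point. Then \eqref{eq:sp} and (i) hold, and $L$ jumps only when $X$ does. The increments of $X$ after $t$ are independent of the past of $(X,L)$, since this property passes to the limit.

By Skorokhod's representation we may assume that, after deterministic or random time changes, the triples converge locally uniformly a.s. If $Y_i(t)>0$, then for some $\delta>0$ and all large $n$ the time-changed $Y^{(n)}_i$ are positive on $[t,t+\delta]$. So the corresponding $\D L^{(n)}_i$, and then $\D L_i$, do not charge this interval. The set $\{Y_i>0\}$ is a countable union of such intervals, whence (ii).

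Thus the limit is a solution. By Lemma~\ref{lem:null}(a), at each jump time $x=Y(t-)+\Delta X(t)\notin N$. The corresponding points $x^{(n)}$ converge to $x$, and so $\Delta L(t)=\lim\ell(x^{(n)})=\ell(x)$. At all other times $x\ge0$, and $0$ is the only solution of~\eqref{eq:lcp}. Hence the limit is admissible.

For existence take $X^{(n)}(t)=X(\lfloor nt\rfloor/n)$ and apply $\ell$ at each jump. This is possible a.s., because the increments of $X$ have densities.
\end{proof}

\section{Uniqueness}
\label{sec:uni}
For $d=1$ we have $R>0$ and $RL(t)=\sup_{s\le t}(-y-X(s))^+$, so that uniqueness is clear. Let $d\ge2$ and assume uniqueness in lower dimensions. By Lemma~\ref{lem:lim} the lower-dimensional laws depend continuously on the starting point.

\subsection{Until the origin is hit}
\label{sec:ext}
We need the following standard extension. Let $J$ be a proper subset of the components, and let $S$ be a stopping time such that $L_j=0$ on $[0,S)$ for all $j\notin J$. Then on $[0,S)$ the pair $(Y_J,L_J)$ solves the problem with data $(X_J,R_J)$, which we call the $J$-problem. We resolve a possible jump of $X_J$ at $S$ by the rule of the $J$-problem, as Lemma~\ref{lem:null}(a) permits. After $S$ we continue with the admissible solution of the $J$-problem, using new increments of $Z$. The result is a solution of the $J$-problem on $[0,\infty)$.

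\begin{lem}
\label{lem:until}
For $y\ne0$ the law of $(Z,L)$ stopped at $\tau$ is the same for all admissible solutions started at $y$, and it is measurable in $y$.
\end{lem}

\begin{proof}
Let $y_j$ be the first largest component of $y$, let $J$ consist of the other indices, and put $S=\inf\{t\colon|X(t)|\ge\kappa|y|\}$. If $\kappa>0$ is small, depending only on $R$, then $Y_j\ge y_j/2$ on $[0,S)$ by~\eqref{eq:osc}. Moreover, at a jump time $t<S$ any solution $l$ of~\eqref{eq:lcp}, or of its version for $J$, has $|l|\le2C_R\kappa|y|$, and so $x_j+(Rl)_j>0$. The two complementarity problems therefore have the same solutions. Hence the above extension is admissible for the $J$-problem, with the induced order.

By the induction hypothesis, with $X_j$ included in $X'$, the joint law of $Z$ on $[0,S]$ and $L$ on $[0,S)$ is determined. By Lemma~\ref{lem:null}(a) and admissibility, $\Delta L(S)$ is a.s.\ a function of $Y(S-)+\Delta X(S)$.

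Repeat this from $Y(S)$, obtaining stopping times $S_1<S_2<\cdots$, and stop if $Y(S_n)=0$. Suppose that the procedure does not stop and that $S_\infty=\lim S_n<\infty$. Then $\kappa|Y(S_n)|\le|X(S_{n+1})-X(S_n)|\to0$. By quasi-left-continuity $Z$ does not jump at $S_\infty$, and so $Y(S_\infty)=0$. In all cases the pieces cover the path up to $\tau$.
\end{proof}

\subsection{Ratio limit at the origin}
Fix $\rho\le r_0$ and a Borel function $f\colon\mbR_+^d\to[0,1]$. By Lemma~\ref{lem:until} the functions
\[
h(y)=\p_y\{\sigma_\rho<\tau\},\qquad g(y)=\e_y[f(Y(\sigma_\rho));\,\sigma_\rho<\tau]
\]
do not depend on the choice of an admissible solution. We have $h(0)=g(0)=0$, and $h>0$ elsewhere. For every stopping time $S\le\sigma_\rho$,
\begin{equation}
\label{eq:harm}
h(y)=\e_y[h(Y(S));\,S<\tau],\qquad g(y)=\e_y[g(Y(S));\,S<\tau].
\end{equation}

\begin{lem}[Ratio limit]
\label{lem:ratio}
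The ratio $w(y)=g(y)/h(y)$ has a limit as $y\to0$.
\end{lem}

\begin{proof}
Fix $\beta\in(\gamma,1)$. Integration of the tail shows that if $\p\{V>u\}\le A/T(u)$ for all $u\ge u_0$, then
\begin{equation}
\label{eq:mom}
\e[T(V)^\beta;\,V>u_0]\le CA\,T(u_0)^{\beta-1}.
\end{equation}

\emph{Step 1: good radii.}
Let
\[
M(s)=\sup_{|y|\le s}h(y),\qquad\varphi(s)=\int_0^{s\wedge1}T(u)^\beta\,\frac{\D u}u.
\]
By Lemma~\ref{lem:scal}, $\varphi$ is comparable with $T^\beta$. Hence $s\varphi'(s)\le C\varphi(s)$, and so $\varphi(\lambda s)\le\lambda^C\varphi(s)$ for $\lambda\ge1$. By~\eqref{eq:esc}, $M(s)/\varphi(s)\to\infty$ as $s\to0$. Given $\delta\in(0,1)$, call $r$ \emph{good} if
\begin{equation}
\label{eq:good}
M(s)\le(1+\delta)M(r)\,\varphi(s)/\varphi(r)\qquad\text{for all }s\ge r.
\end{equation}
A point at which the supremum of $M/\varphi$ over $[\ve,\infty)$ is attained up to the factor $1+\delta$ is good. Since $M\le1$ and this supremum tends to infinity as $\ve\to0$, there are arbitrarily small good radii. Below, $r$ is good and sufficiently small.

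\emph{Step 2: $h$ is large on a ball.}
Choose $y$ with $|y|\le r$ and $h(y)\ge(1-\delta)M(r)$. Put $s=\delta r$, and let $U$ be the uniform law on $B(y+s\one,s/2)$. We show that $\delta$ can be fixed, independently of $r$, so that
\begin{equation}
\label{eq:harnack}
\int h\,\D U\ge M(r)/2.
\end{equation}
Start at $y$, take $\theta$ from Lemma~\ref{lem:steer} for the scale $s$ and $K=K_0$, and let $S=\theta\wedge\inf\{t\colon|X(t)|>C_{K_0}s\}$. The law of $Y(S)$ dominates $c_1U$, where $c_1>0$ depends on neither $\delta$ nor $r$. By~\eqref{eq:harm},
\[
(1-\delta)M(r)\le\e h(Y(S))\le c_1\int h\,\D U+(1-c_1)M(r)+\e\big(h(Y(S))-M(r)\big)^+.
\]
Let $V=|Y(S)-y|\le Cs+C_R|\Delta X(S)|$. If $\delta$ is small and $u\ge\sqrt\delta\,r$, then $V>u$ requires a jump of $X$ larger than $u/(2C_R)$ by the time $\theta$. So $\p\{V>u\}\le CT(\delta r)/T(u)$ for such $u$. By~\eqref{eq:good}, $h(Y(S))\le(1+\delta)M(r)\varphi(r+V)/\varphi(r)$. We bound $\varphi(r+V)/\varphi(r)$ by $(1+\sqrt\delta)^C$ when $V\le\sqrt\delta\,r$, and by $C+C(T(V)/T(r))^\beta$ otherwise. Then~\eqref{eq:mom} gives
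\[
\frac{\e(h(Y(S))-M(r))^+}{M(r)}\le(1+\delta)(1+\sqrt\delta)^C-1+C\,\frac{T(\delta r)}{T(\sqrt\delta\,r)}.
\]
The last term is at most $C\delta^{a/2}$. So the right side tends to zero with $\delta$, uniformly in $r$, and~\eqref{eq:harnack} follows. From now on $\delta$ is fixed, and constants may depend on $\delta$ and $\rho$.

\emph{Step 3: bounds on $h$.}
For $0<|x|\le r$ write $q(x)=\p_x\{\sigma_r<\tau\}$. Apply~\eqref{eq:harm} at $\sigma_r$. Using~\eqref{eq:esc} for the lower bound, and \eqref{eq:good}, \eqref{eq:over} and~\eqref{eq:mom} for the upper bound, we get
\begin{equation}
\label{eq:hbounds}
c\,q(x)T(r)^\gamma\le h(x)\le C\,q(x)M(r).
\end{equation}

\emph{Step 4: minorization.}
By~\eqref{eq:over} there is a constant $K_1$ such that $|Y(\sigma_r)|\le K_1r$ with probability at least $1/2$, given $\sigma_r<\tau$. Fix $K$ so large that, for every starting point $z$ with $r\le|z|\le K_1r$, the target set of Lemma~\ref{lem:steer} at the scale $r$ contains the support of $U$. Let $\theta$ be the corresponding time. Define a new stopping time $S$ as follows. If $|Y(\sigma_r)|>K_1r$, put $S=\sigma_r$. Otherwise let $S$ be the minimum of $\sigma_r+\theta$ and the first time $t\ge\sigma_r$ with $|X(t)-X(\sigma_r)|>C_Kr$. For small $r$ we have $S\le\sigma_\rho$. By~\eqref{eq:harm},
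\[
\pi_x(A)=\e_x[h(Y(S));\,Y(S)\in A,\ S<\tau]/h(x)
\]
is a probability measure and $w(x)=\int w\,\D\pi_x$. By Lemma~\ref{lem:steer} and the upper bound in~\eqref{eq:hbounds},
\[
\pi_x(A)\ge\frac{c\,q(x)}{h(x)}\int_Ah\,\D U\ge\frac c{M(r)}\int_Ah\,\D U.
\]
The measure on the right does not depend on $x$. By~\eqref{eq:harnack} its mass is at least a constant $c_2>0$, independent of $r$.

Fix $b>0$. For small $r$ the event $\{|Y(S)|>b,\ S<\tau\}$ requires $\sigma_r<\tau$, together with either $|Y(\sigma_r)|>b$ or a jump of $X$ larger than $b/(2C_R)$ in $(\sigma_r,\sigma_r+\theta]$. Its probability is at most $Cq(x)T(r)/T(b)$. The lower bound in~\eqref{eq:hbounds} then gives $\pi_x\{|z|>b\}\le CT(r)^{1-\gamma}/T(b)$.

Let $\omega(b)$ be the oscillation of $w$ on $\{0<|y|\le b\}$. Since $0\le w\le1$, cancelling the common part of the measures $\pi_x$ yields
\[
\omega(r)\le(1-c_2)\,\omega(b)+CT(r)^{1-\gamma}/T(b).
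\]
Let $r\to0$ along good radii, and then let $b\to0$. We get $\omega(0+)\le(1-c_2)\omega(0+)$, so that $\omega(0+)=0$.
\end{proof}

\subsection{Starting at the origin}
For a solution started at $0$ and $\ve\le r_0$ put $\tau_0=0$ and
\[
\tau_k'=\inf\{t\ge\tau_k\colon|Y(t)|\ge\ve\},\qquad\tau_{k+1}=\inf\{t\ge\tau_k'\colon Y(t)=0\}.
\]
These times tend to infinity or are eventually infinite, because $Y$ is c\`adl\`ag.

\begin{lem}[Exit law]
\label{lem:exit}
For $\rho\le r_0$ the law of $Y(\sigma_\rho)$ is the same for all admissible solutions started at $0$.
\end{lem}

\begin{proof}
Let $\ve<\rho$. Since $\sigma_\rho<\infty$, there is exactly one $k$ with $\tau_k<\sigma_\rho<\tau_{k+1}$, and then $\tau_k'\le\sigma_\rho$. Conditioning at the times $\tau'_k$ gives
\[
\e f(Y(\sigma_\rho))=\int w\,\D\pi^\ve,\qquad\pi^\ve(A)=\sum_k\e[h(Y(\tau_k'));\,Y(\tau_k')\in A,\ \tau_k<\sigma_\rho].
\]
The case $f=1$ shows that $\pi^\ve$ is a probability measure. For $b\ge2\ve$ the compensation formula yields
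\[
\pi^\ve\{|z|>b\}\le\frac C{T(b)}\,\e\int_0^{\sigma_\rho}1\{|Y(t)|\le\ve\}\,\D t.
\]
This tends to zero with $\ve$ by Lemma~\ref{lem:null}(a), since $\e\sigma_\rho<\infty$. Hence $\e f(Y(\sigma_\rho))=\lim_{y\to0}w(y)$, which does not depend on the solution.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:inv}]
Consider an admissible solution started at $0$. Remove the predictable set $E_\ve=\bigcup_k(\tau_k,\tau_k']$ from the time axis, and concatenate the increments of $(Z,L)$ over the remaining intervals $(\tau_k',\tau_{k+1}]$. By Lemmas~\ref{lem:exit} and~\ref{lem:until} these pieces are independent and identically distributed, up to the first infinite one, with a law that does not depend on the solution. So the concatenated process has a uniquely determined law. Its value at time $u$ is
\[
(Z,L)(t_\ve)-\int_0^{t_\ve}1_{E_\ve}\,\D(Z,L),\qquad t_\ve=\inf\{t\colon|[0,t]\setminus E_\ve|>u\}\ge u.
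\]

On $E_\ve$ we have $|Y(t-)|\le\ve$. By Lemma~\ref{lem:null}, both $|E_\ve\cap[0,t]|$ and $\int_0^t1_{E_\ve}\D L$ tend to zero a.s.\ as $\ve\to0$. In particular, $t_\ve\to u$. Splitting $Z$ into a drift, a square-integrable martingale and a compound Poisson process, we see that also $\int_0^t1_{E_\ve}\D Z\to0$ in probability, locally uniformly in $t$. By right-continuity the concatenated process converges in probability to $(Z,L)(u)$ for each $u$. Hence the law of $(Z,L)$ is unique. For $y\ne0$ we combine this with Lemma~\ref{lem:until}, which completes the induction.

Existence and Theorem~\ref{thm:inv} now follow from Lemma~\ref{lem:lim}. Uniqueness and conditioning give the Markov property. Theorem~\ref{thm:inv} gives continuity in $y$, and with $|Y(t)-y|\le2C_R\sup_{s\le t}|X(s)|$ this yields the Feller property.

Finally, let $R$ be arbitrary and suppose that solutions exist for all $y$. Given a non-empty $I$, start at the point with $y_I=0$ and the other components equal to $1$. Then $L_j=0$, $j\notin I$, up to a positive random time. By Lemma~\ref{lem:step}, $\p\{X(\theta(r))<0\}\ge c$ for all small $r$. So with positive probability $R_IL_I(t)\ge-X_I(t)>0$ at some time $t$. Perturbing $L_I(t)\ge0$ to a positive vector, we see that $R$ is completely-$\mcS$.
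\end{proof}

\section{Domination}
\label{sec:dom}
\subsection{The result}
In this section $R$ is symmetric and completely-$\mcS$, and $\mu=\e X(1)$ is finite. Put
\[
Q(l)=\tfrac12\,l\cdot Rl+\mu\cdot l,\qquad l\in\mbR_+^d.
\]
We have $l\cdot Rl>0$ for all non-zero $l\ge0$. Indeed, at a minimizer of this form on the simplex, with support $I$, the vector $R_Il_I$ is $\one$ times the minimum, and $v^I\cdot R_Il_I>0$. Hence $Q$ attains its minimum on the orthant.

We assume that $\mu\notin N$, which excludes finitely many proper subspaces. Then the set $\mcK$ of solutions of~\eqref{eq:lcp} at $x=\mu$ is finite. For $l\in\mcK$ with support $I$ the matrix $R_I$ is invertible and $(\mu+Rl)_j>0$ for $j\notin I$. Consequently, the local minimizers of $Q$ are the points of $\mcK$ for which $R_I$ is positive definite (or $I$ is empty), and they are strict.

\begin{thm}[Domination]
\label{thm:dom}
Assume~\eqref{A1} and~\eqref{A2}, let $R$ be symmetric and completely-$\mcS$, and let $\mu\notin N$. For any solution, started at any point, a.s.
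\[
L(t)/t\to l_\infty,\qquad Y(t)/t\to\mu+Rl_\infty,
\]
where $l_\infty$ is a local minimizer of $Q$ on $\mbR_+^d$. Every local minimizer occurs with positive probability.
\end{thm}

Thus the components outside the support of $l_\infty$ grow linearly and dominate the others. In particular, $Y$ escapes at a linear speed a.s., unless $R$ is positive definite and $R^{-1}\mu<0$. By rescaling $Y$ and $L$, the theorem extends to matrices that become symmetric after multiplication by positive diagonal matrices on both sides. In the regime of~\cite{FFI} the set $\mcK$ has three points, and the two local minimizers describe the two kinds of total domination.

As another example, let $\mu=-\one$, and let $R$ be the identity plus $r>1$ times the adjacency matrix of a graph. For all but finitely many $r$ the theorem applies. It shows that the components which fail to grow linearly form a random maximal independent set, and that every such set occurs.

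Stability of reflected Brownian motion in the positive definite case goes back to~\cite{Chen}, and symmetric interactions in a related model of inhibitory networks were studied in~\cite{KMR}. The use of $Q$ as a Lyapunov function parallels the analysis of fictitious play in~\cite{MS}. The main point below is that the noise rules out all other points of $\mcK$.

\subsection{Proofs}
We begin with a deterministic lemma. Consider c\`adl\`ag paths
\begin{equation}
\label{eq:path}
Y(t)=\mu t+W(t)+R\lambda(t)\ge0,\qquad|W(t)|\le\ve t,\qquad t\ge t_0>0,
\end{equation}
where $\ve\le1$, the path $\lambda\ge0$ is non-decreasing, and $\int Y\cdot\D\lambda=0$. Put $l(t)=\lambda(t)/t$.

\begin{lem}[Descent]
\label{lem:desc}
Suppose that $|l(t_0)|\le B$. The following holds with constants depending on $B$.
\begin{itemize}
\item[(a)] The jumps of $l$ are at most $C\ve$.
\item[(b)] For each $\eta>0$ there is $\delta>0$ such that, for all small $\ve$, $\dist(l(t),\mcK)\ge\eta$ implies $Q(l(2t))\le Q(l(t))-\delta$.
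\item[(c)] For each $q\notin Q(\mcK)$ and all small $\ve$, $Q(l(t_0))\le q$ implies $Q(l(t))\le q+C\ve$ for all $t\ge t_0$.
\end{itemize}
\end{lem}

\begin{proof}
By~\eqref{eq:osc}, $|\lambda(s)-\lambda(t)|\le C(s-t+\ve s)$ for $s\ge t$. Hence $|l|\le C$, and
\begin{equation}
\label{eq:mod}
|l(s)-l(t)|\le C\big((s-t)/t+\ve\big),\qquad t\le s\le2t,
\end{equation}
which gives (a). We have $\D l=(\D\lambda-l\,\D u)/u$ and $\nabla Q(l(u))=(Y(u)-W(u))/u$. Also, $\D Q(l)=\nabla Q(l)\cdot\D l-\frac12\Delta l\cdot R\Delta l$, and $\Delta l\cdot R\Delta l\ge0$ since $\Delta l\ge0$. As $Y\cdot\D\lambda=0$, we obtain
\begin{equation}
\label{eq:desc}
Q(l(s))-Q(l(t))\le-\int_t^s\frac{Y(u)\cdot l(u)}{u^2}\,\D u+C\ve,\qquad t\le s\le2t.
\end{equation}

If $\dist(l(t),\mcK)\ge\eta$ and $\ve$ is small, then by~\eqref{eq:mod} the distance stays at least $\eta/2$ on $[t,(1+\kappa)t]$ for some $\kappa=\kappa(\eta)\in(0,1)$. On this interval $Y(u)\cdot l(u)/u\ge c(\eta)>0$ for small $\ve$. Indeed, otherwise compactness would give a solution of~\eqref{eq:lcp} at $x=\mu$ lying outside $\mcK$. This proves (b).

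For (c) choose $\eta'>0$ so that $[q-\eta',q]$ misses $Q(\mcK)$. If $Q(l(t))\in[q-\eta',q]$, then $Q(l(2t))\le q$ by (b). If $Q(l(t))<q-\eta'$, the same follows from~\eqref{eq:desc}. So $Q(l(2^kt_0))\le q$ for all $k$, and~\eqref{eq:desc} covers the intermediate times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
Write $\bar X(t)=X(t)-\mu t$, so that $\bar X(t)/t\to0$ a.s.

\emph{Step 1: convergence.}
Apply Lemma~\ref{lem:desc} with $\lambda=L$ and $W=y+\bar X$. By~\eqref{eq:osc}, $l(t)=L(t)/t$ is eventually bounded by a constant, and $\ve$ can be taken arbitrarily small by increasing $t_0$. By (c), $\liminf Q(l(t))<q$ implies $\limsup Q(l(t))\le q$ for every $q\notin Q(\mcK)$. Hence $Q(l(t))$ converges. By (b), $\dist(l(t),\mcK)\to0$, and by (a), $l(t)$ converges to a point $l_\infty\in\mcK$.

\emph{Step 2: local minimizers occur.}
Let $l^*$ be a local minimizer and $y^*=\mu+Rl^*$. Choose $\rho,\eta>0$ so that $l^*$ is the only point of $\mcK$ within distance $2\rho$ of $l^*$, and so that $Q\ge Q(l^*)+2\eta$ at the points of the orthant whose distance from $l^*$ lies in $[\rho,2\rho]$. Consider a solution started at $z\in B(t_0y^*,\ve t_0/2)$. After a time shift by $t_0$ it has the form~\eqref{eq:path} with
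\[
\lambda(t)=t_0l^*+L(t-t_0),\qquad W(t)=z-t_0y^*+\bar X(t-t_0).
\]
For large $t_0$ the bound on $W$ holds with probability at least $1/2$. For small $\ve$, parts (a) and (c), with some $q\in(Q(l^*),Q(l^*)+\eta)$, keep $l(t)$ within $\rho$ of $l^*$. Then $l_\infty=l^*$. By Lemma~\ref{lem:steer} with $r=r_0$ and large $K$, the above ball is reached with positive probability. Therefore $\p\{l_\infty=l^*\}$ is bounded below, uniformly over all solutions started in a given bounded set.

\emph{Step 3: reduction to full support.}
Let $l^*\in\mcK$ have support $I$ and not be a local minimizer. On $\{l_\infty=l^*\}$ the components $Y_j$, $j\notin I$, tend to infinity, so that the corresponding $L_j$ are constant after some integer time $n$. Start at time $n$, stop when one of these $L_j$ increases, and extend as in \S\ref{sec:ext} to a solution of the $I$-problem. This shows that it suffices to prove $\p\{l_\infty=l^*\}=0$ for the $I$-problem. So we may assume that $l^*>0$ and $\mu=-Rl^*$, where $R$ is invertible but not positive definite.

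\emph{Step 4: other points do not occur.}
We show that $\p\{l_\infty\ne l^*\}\ge c>0$ for all solutions and all starting points. Then $\p\{l_\infty=l^*\mid\mcF_n\}\le1-c$ for all $n$, and L\'evy's zero--one law completes the proof.

Let $F(z)=\frac12z\cdot R^{-1}z$. For a solution started at $z$ we have $Y-\bar X=z+R(L-l^*t)$, and so, as in the lemma,
\[
\D F(Y-\bar X)\le(Y-\bar X)\cdot(\D L-l^*\D t)=-l^*\cdot Y\,\D t-\bar X\cdot(\D L-l^*\D t).
\]
Put $x=|z|$, and suppose that $|\bar X|\le\eta x$ and $|Y|>x/2$ on $[0,Ax]$, where $\eta\le1\le A$. On this interval $|L|+|Y|\le CAx$ by~\eqref{eq:osc}, and we obtain
\[
F(Y(Ax))\le(C-cA+C\eta A)\,x^2.
\]
Fix $\eta$ small and then $A$ large, so that the right side is at most $-x^2$. Thus, if $x\ge x_0$ and $|\bar X|\le\eta x$ on $[0,Ax]$, then by the time $Ax$ either $|Y|$ has dropped to $x/2$ or below, or $Y$ has entered the set
\[
H=\{z'\colon|z'|\ge x_0/2,\ F(z')\le-c_3|z'|^2\},
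\]
where $c_3>0$ does not depend on $x_0$.

For $x\in[2^j,2^{j+1})$ the condition on $\bar X$ fails with probability at most
\[
p_j=\p\Big\{\sup_{t\le A2^{j+1}}|\bar X(t)|>\eta2^j\Big\}.
\]
We have $\sum_{j\ge0}p_j<\infty$. To see this, apply the law of large numbers and the second Borel--Cantelli lemma to the increments of $\bar X$ on the intervals $[A2^{j+1},A2^{j+2}]$. Now restart each time $|Y|$ has halved. Different rounds correspond to different $j$. So, for large $x_0$, the process enters $H\cup B(0,x_0)$ with probability at least $1/2$, from any starting point.

From $B(0,x_0)$, Step~2 applied to a global minimizer of $Q$ gives $\p\{l_\infty\ne l^*\}\ge c$. For a start at $z\in H$ put $t_0=K|z|$, where the constant $K$ is so large that $t_0l^*+R^{-1}z\ge0$. After a time shift the solution has the form~\eqref{eq:path} with
\[
\lambda(t)=t_0l^*+R^{-1}z+L(t-t_0),\qquad W(t)=\bar X(t-t_0).
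\]
Here $l(t_0)$ is bounded and
\[
Q(l(t_0))=Q(l^*)+F(z)/t_0^2\le Q(l^*)-c_3/K^2.
\]
Apply Lemma~\ref{lem:desc}(c) with some $q\in(Q(l^*)-c_3/K^2,Q(l^*))$ and with $\ve$ so small that $q+C\ve<Q(l^*)$. If $x_0$ is large, the bound on $W$ holds with probability at least $1/2$, and on this event $l_\infty\ne l^*$.
\end{proof}

\section{Examples of non-uniqueness}
\label{sec:non}
We do not claim that~\eqref{A1} and~\eqref{A2} are necessary for uniqueness, but they cannot simply be dropped. The first example below shows that the index $1$ is the exact threshold for symmetric stable processes with drift. The second shows that it is not enough for each component to satisfy the assumptions on its own scale.

\begin{prop}
In each of the following cases $R$ is completely-$\mcS$, and there are two admissible solutions started at the origin with different laws.
\begin{itemize}
\item[(i)] $X(t)+t\one$ is a rotationally invariant stable process in $\mbR^2$ of index $\alpha<1$, and $R=\left(\begin{smallmatrix}1&2\\2&1\end{smallmatrix}\right)$.
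\item[(ii)] $X$ has independent components, $X_1$ is a standard Brownian motion, $X_2$ and $X_3$ are centred spectrally positive stable processes of index $\alpha\in(1,2)$, and $R=\left(\begin{smallmatrix}1&0&0\\-1&1&2\\-1&2&1\end{smallmatrix}\right)$.
\end{itemize}
\end{prop}

\begin{proof}
In (i) the matrix is positive, and in (ii) the restrictions of $u=(1,2,2)$ verify the completely-$\mcS$ property. Lemma~\ref{lem:lim} remains valid in both cases. Its proof used the assumptions only to know that the increments have densities and that jumps avoid $N$. The former is clear. The latter holds in (i) because $\nu$ has a density, and is not needed in (ii) because there are no negative jumps.

In (i) let $\{i,j\}=\{1,2\}$, $A(t)=t$ and $\xi=X$. In (ii) let $\{i,j\}=\{2,3\}$, $A(t)=\sup_{s\le t}(-X_1(s))$ and $\xi=X-A\one$; note that $L_1=A$ when $y_1=0$. In both cases
\[
Y_i=y_i+\xi_i+L_i+2L_j,
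\]
and $A$ is continuous and positive on $(0,\infty)$. Moreover, $\xi_i(t)/A(t)\to-1$ a.s.\ as $t\downarrow0$, and likewise for $j$. This follows from the standard small-time estimates~\cite[\S47]{Sato}; in (ii) compare both processes with $t^\kappa$, where $1/2<\kappa<1/\alpha$. Choose $t_0$ so that the event $G$ that $|\xi_k+A|\le A/4$ on $[0,t_0]$ for $k=i,j$ has probability greater than $2/3$.

Start with $y_i=1/n$ and the other components equal to zero, and let $\zeta=\inf\{t\colon L_i(t)>0\}$. On $G\cap\{\zeta\le t_0\}$ we have $L_j\ge3A/4$ on $[0,\zeta)$, and so
\[
Y_i(\zeta)\ge1/n-5A(\zeta)/4+3A(\zeta)/2>0.
\]
This contradicts the definition of $\zeta$. Hence $L_i(t_0)=0$ on $G$. Letting $n\to\infty$ along a subsequence, we obtain an admissible solution started at $0$ with $\p\{L_i(t_0)=0\}>2/3$. By symmetry there is one with $\p\{L_j(t_0)=0\}>2/3$. If their laws agreed, then $L_i(t_0)=L_j(t_0)=0$ would have probability greater than $1/3$. But this event is disjoint from $G$, on which $\xi_i(t_0)<0$.
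\end{proof}

\end{document}
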